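# The exact region in which the proportion of false null hypotheses can be consistently estimated

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that about $m^{1-\beta}$ of $m$ independent Normal statistics have non-zero means, each at least $\sqrt{2r\ln m}$ in magnitude and otherwise arbitrary. We show that the proportion of non-zero means can be estimated uniformly consistently when $r>r^*(\beta)$, and cannot when $r<r^*(\beta)$. The curve $r^*$ is new, and we give it explicitly in terms of a random walk with hyperbolic secant steps. For $1/2<\beta<1$ it lies strictly above the Ingster–Donoho–Jin detection boundary and strictly below the Meinshausen–Rice boundary $r=2\beta-1$. For $r^*(\beta)<r<\beta$ we also determine the exponent of the minimax relative error, as the value of an obstacle problem for subharmonic functions. A single estimator attains the boundary and all of these exponents. It uses neither $\beta$ nor $r$, and it is a finite-sample lower confidence bound for every vector of means.

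*Keywords:* Entire functions, integral equations, minimax estimation, obstacle problem, phase diagram, proportion of false null hypotheses, sparse Normal means.

*MSC:* Primary 62C20; Secondary 62G05, 31A05, 35R35.

## 1. Introduction

In large-scale testing, false null hypotheses are often too weak to be identified individually, yet their number matters. It is the scientific target of the astronomical survey that motivated [18], and it is an input to adaptive false discovery rate procedures. The standard benchmark has $m$ independent $z$-scores, of which a proportion of about $m^{-\beta}$ have non-zero means of size $\sqrt{2r\ln m}$ or more.

Two curves in the $(\beta,r)$ plane are well understood. For $1/2<\beta<1$, the presence of signals can be detected above
$$\rho(\beta)=\begin{cases}\beta-1/2,&\beta\le 3/4,\\ (1-\sqrt{1-\beta})^2,&\beta>3/4,\end{cases}$$
by [11, 15]. The signals can be identified above $r=\beta$; see [1]. This paper finds the curve above which they can be counted, without assuming that they are equal.

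### 1.1. A brief review on existing results

Jin [16] estimated the proportion by averaging a function of the data whose expectation approximates the indicator of a false null hypothesis. Chen [9] formulated this idea as an integral equation, solved the equation for many families of distributions, and proved uniform consistency for $\beta<1/2$. Chen also observed that the Fourier-type solutions are unlikely to reach proportions below $m^{-1/2}$, and left optimality open.

For $\beta>1/2$, Meinshausen and Rice [18] gave an estimator that is consistent when $r>2\beta-1$ and fails when $r<2\beta-1$. Cai, Jin and Low [6] asked for the precise region where consistent estimation is possible. They proved that it is the whole detectable region when all non-zero means are equal. Carpentier and Verzelen [7] allowed arbitrary means and found the required signal strength up to a constant factor, which does not locate a curve in the $(\beta,r)$ plane. Rates under smoothness assumptions are in [5], and finite-sample conservative estimators are studied in [4]. To our knowledge, the region for unequal means has not been determined.

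| Reference | Non-zero means | Result |
|---|---|---|
| [9, 16] | Unequal | Consistency for $\beta<1/2$ |
| [18] | Common p-value distribution | Consistency for $r>2\beta-1$ |
| [6] | Equal | Sharp boundary $\rho$, and rates |
| [7] | Unequal | Signal strength up to a constant factor |
| This paper | Unequal | Sharp boundary $r^*$, and exact exponents |

**Table 1.** Results on estimating a vanishing proportion of non-zero Normal means.

### 1.2. Main contributions and summary of results

- **The estimable region.** Uniformly consistent estimation is possible above an explicit curve $r^*$ and impossible below it, even if all signals are known to be positive (Theorem 3 and Corollary 1).
- **Its position.** For $1/2<\beta<1$ we have $\rho(\beta)<r^*(\beta)<2\beta-1$, and $r^*$ has slope $4/\pi$ at $\beta=1/2$ (Theorem 4). So the coincidence of detection and estimation found in [6] fails for unequal means at every such $\beta$, and the boundary of [18] is never optimal.
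- **The speed of convergence.** For $r^*(\beta)<r<\beta$, the minimax relative error is $m^{-\kappa(\beta,r)+o(1)}$, where $\kappa$ is given in Definition 2 (Theorems 2 and 5).
- **Adaptation.** One estimator, built from solutions of the integral equation of [9], attains all of these speeds. It is also a valid lower confidence bound for every $m$ and every vector of means (Theorem 1).
- **Testing.** The same $\kappa$ gives the exact exponent for testing whether the number of signals exceeds $m^{1-\beta}$ (Theorem 6).

Several tools come from elsewhere. The duality between averages of a kernel and two-point lower bounds is due to [12, 17, 20], and Polyanskiy and Wu [20] evaluate such dual problems by complex analysis. The link between weighted spaces of entire functions and subharmonic envelopes is familiar from Bergman kernel asymptotics [3]. Our free boundary is described by a Schwarz function [10]. What is new is the reduction of proportion estimation to a particular obstacle problem, and the solution of that problem.

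### 1.3. Notations and conventions

We write $L=\ln m$, $\iota=\sqrt{-1}$ and $\zeta=x+\iota y$. The standard Normal density is $\phi$, $\phi_\mu=\phi(\cdot-\mu)$, and $\mathbb E_\mu$ is expectation under $\phi_\mu$. The Dirac mass at $s$ is $\delta_s$, and $C$ is a constant that may change between occurrences. For given $\beta$ and $r$,
$$c=\beta-\tfrac12,\qquad d=\tfrac12(1-\beta),\qquad a=\sqrt r,\qquad u_m=\sqrt{2rL}.$$

### 1.4. Organization of paper

Section 2 formulates the problem and defines $\kappa$. Section 3 constructs the estimator. Section 4 gives the boundary, and Section 5 the non-existence results. Section 6 is a discussion. All proofs are in the appendices.

## 2. The estimation problem and strategy

Let $z_1,\dots,z_m$ be independent, with $z_i\sim\mathsf{Normal}(\mu_i,1)$ and $\boldsymbol\mu=(\mu_1,\dots,\mu_m)$. Put
$$m_1=\#\{i:\mu_i\ne0\},\qquad \pi_{1,m}=m_1/m,\qquad N(u)=\#\{i:|\mu_i|\ge u\}.$$
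For $0<\beta<1$ and $r>0$, let
$$\mathcal Q_m(\beta,r)=\left\{\boldsymbol\mu\in\mathbb R^m:\ \tfrac12m^{1-\beta}\le m_1\le m^{1-\beta},\ N(u_m)=m_1\right\}.$$
Let $\mathcal Q_m^+(\beta,r)$ be the subset of vectors with non-negative entries.

**Definition 1.** An estimator $\tilde\pi_m$ is *uniformly consistent* on $\mathcal Q_m$ if, for every $\varepsilon>0$,
$$\sup_{\boldsymbol\mu\in\mathcal Q_m}\Pr\{|\tilde\pi_m/\pi_{1,m}-1|>\varepsilon\}\to0.$$

### 2.1. The integral equation and the obstacle problem

Following [9, 16], with the roles of $0$ and $1$ exchanged, we estimate $m_1$ by $\sum_iK(z_i)$. We want
$$\psi_K(\mu)=\int K(x)\phi(x-\mu)\,dx \tag{1}$$
to vanish at $0$ and to be close to $1$ for $|\mu|\ge u_m$. If $\mathbb E_0K^2<\infty$, then $\psi_K$ is entire, and the Cauchy–Schwarz inequality gives
$$|\psi_K(z)|\le(\mathbb E_sK^2)^{1/2}e^{|z-s|^2/2},\qquad z\in\mathbb C,\ s\in\mathbb R. \tag{2}$$

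The next definition is motivated as follows. Scale $K$ so that $\sum_iK(z_i)$ has standard deviation about $m^{1-\beta}$, and so that $\psi_K$ varies by about $1$ over the possible signals. Then (2) restricts the subharmonic function $L^{-1}\ln|\psi_K'(\sqrt{2L}\,\zeta)|$ in three ways. The first comes from the variance of the nulls, the second from the variance of the signals, and the third from the bias. The question is how far $\psi_K$ can still climb between $0$ and $u_m$.

**Definition 2.** For $J=\mathbb R$ or $J=[0,\infty)$, let $\mathcal S_J(\beta,r)$ be the set of subharmonic functions $h$ on $\mathbb C$ such that
$$h(\zeta)\le|\zeta|^2-c\ \text{ on }\mathbb C,\qquad h(\zeta)\le y^2+d\ \text{ if }x\in J,\qquad h(x)\le0\ \text{ if }x\in J,\ |x|\ge a.$$
Set
$$\kappa_J(\beta,r)=\sup\{h(x):h\in\mathcal S_J(\beta,r),\ 0\le x\le a\}.$$
We write $\kappa=\kappa_{\mathbb R}$ and $\kappa_+=\kappa_{[0,\infty)}$.

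**Lemma 1.** *The exponent $\kappa$ is non-increasing in $\beta$ and non-decreasing in $r$. It satisfies $\min(0,-c)\le\kappa\le\kappa_+\le d$, and $\kappa<d$ when $r<\beta$. Every $h\in\mathcal S_J(\beta,r)$ satisfies*
$$h(x)\le d-(\sqrt\beta-x)^2\qquad\text{for }\sqrt\beta/2\le x\le\sqrt\beta. \tag{3}$$

## 3. The construction

Let $\mathcal K$ be the set of bounded Borel functions $K$ with $\psi_K(0)=0$ and $0\le\psi_K\le1$ on $\mathbb R$. For $k\ge1$ and $u>0$, define
$$v(K;k)=\left(m\,\mathbb E_0K^2+k\|K\|_\infty^2\right)^{1/2},\qquad \Delta_m(k,u)=\inf_{K\in\mathcal K}\Big[k\sup_{|\mu|\ge u}\{1-\psi_K(\mu)\}+v(K;k)\Big].$$
This is a convex program that does not involve the data.

Let $\mathcal G_m$ consist of the pairs $(k,u)$ with $k\in\{1,2,4,\dots,2^{\lceil\log_2m\rceil}\}$ and $u\in\{1,\dots,\lceil\sqrt{2L}\rceil\}$. For each pair, fix a kernel $K=K_{k,u}\in\mathcal K$ that attains the infimum to within $1$, and put $\lambda=\{2v(K;k)+2\}^{-1}$. For $\alpha\in(0,1)$, define
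$$T_{k,u}=\sum_{i=1}^m\left\{K(z_i)-\lambda K^2(z_i)\right\}-\frac1\lambda\ln\frac{|\mathcal G_m|}{\alpha}.$$
The estimator is
$$\hat m_1=\max\Big(0,\max_{(k,u)\in\mathcal G_m}T_{k,u}\Big),\qquad\hat\pi_m=\hat m_1/m.$$

**Theorem 1.** *For every $m\ge2$ and $\boldsymbol\mu\in\mathbb R^m$, we have $\Pr(\hat m_1\le m_1)\ge1-\alpha$. Moreover, for each $(k,u)\in\mathcal G_m$ with $k\ge m_1$, with probability at least $1-\alpha$,*
$$\hat m_1\ge N(u)-2\{\Delta_m(k,u)+2\}\left\{1+\ln(|\mathcal G_m|/\alpha^2)\right\}.$$

### 3.1. Uniform consistency and speed of convergence

The next result turns an admissible subharmonic function into a solution of (1).

**Proposition 1.** *Let $\beta,r\in(0,1)$ and $\delta>0$. For all large $m$ there is a bounded $K$ such that $\psi=\psi_K$ is even, vanishes at $0$, is non-decreasing on $[0,\infty)$, and satisfies*
$$\psi(u_m)\ge m^{\kappa-\delta},\quad\psi(\infty)-\psi(u_m-1)\le m^\delta,\quad\mathbb E_0K^2\le m^{1-2\beta+\delta},\quad\|K\|_\infty^2\le m^{1-\beta+\delta}.$$

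**Theorem 2.** *Take $\alpha=1/m$. Let $\beta,r\in(0,1)$ and $\delta>0$. For all large $m$ and all $\boldsymbol\mu$ with $m_1\le m^{1-\beta}$,*
$$\Pr\left\{N(u_m)-m^{1-\beta-\kappa+\delta}\le\hat m_1\le m_1\right\}\ge1-2/m.$$
*In particular, on $\mathcal Q_m(\beta,r)$ we have $1-2m^{-\kappa+\delta}\le\hat\pi_m/\pi_{1,m}\le1$ with this probability.*

The first statement allows signals weaker than $u_m$. They may be missed, but they do not affect the guarantee for the others.

## 4. The boundary of the estimable region

By Theorem 2, $\hat\pi_m$ is uniformly consistent wherever $\kappa>0$. We now identify this set.

Let $Y_1,Y_2,\dots$ be independent with the hyperbolic secant density
$$\omega(s)=\frac1{2\pi\cosh(s/2)}.$$
For $\Theta>0$ and $\theta\in\mathbb R$, let $W_n=\theta+Y_1+\dots+Y_n$ and $\tau=\min\{n\ge1:|W_n|\le\Theta\}$. Define
$$\sigma_\Theta(\theta)=\theta-\mathbb E\,W_\tau.$$

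**Theorem 3.** *As $\Theta$ ranges over $(0,\infty)$, the equations*
$$\beta=\frac{\pi^2}{\pi^2+2\sigma_\Theta(\Theta)^2},\qquad r^*=\beta\left\{1-\frac2{\pi^2}\int_0^\Theta\sigma_\Theta(s)\coth s\,ds\right\}^2 \tag{4}$$
*trace the graph of a function $r^*$ on $(1/2,1)$. Put $r^*(\beta)=0$ for $\beta\le1/2$. Then, for $0<\beta<1$ and $r>0$:*

1. *if $r>r^*(\beta)$, then $\kappa(\beta,r)>0$;*
2. *if $r<r^*(\beta)$, then $\kappa(\beta,r)=\kappa_+(\beta,r)<0$.*

**Theorem 4.** *For $1/2<\beta<1$,*
$$\max\left\{\rho(\beta),\ \frac4\pi\Big(\beta-\frac12\Big)\right\}<r^*(\beta)<\min\left\{2\beta-1,\ \Big(\sqrt\beta-\frac{\sqrt{2(1-\beta)}}\pi\Big)^2\right\}.$$
*Further,*
$$r^*(\beta)=\frac4\pi\Big(\beta-\frac12\Big)+O\Big(\big(\beta-\tfrac12\big)^2\Big)\quad\text{as }\beta\downarrow\tfrac12,$$
$$\sqrt{r^*(\beta)}=\sqrt\beta-\frac{\sqrt{2(1-\beta)}}\pi+O\big((1-\beta)^{3/2}\big)\quad\text{as }\beta\uparrow1.$$

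For example, $0.318<r^*(3/4)<0.411$. At this $\beta$, detection requires $r>0.25$, and the estimator of [18] requires $r>0.5$.

## 5. Non-existence results

The lower bounds rest on two Normal mixtures that have different proportions but cannot be distinguished.

**Proposition 2.** *Let $0<r<\beta<1$, $\delta>0$, $p=m^{-\beta}$, and let $J=\mathbb R$ or $[0,\infty)$. For all large $m$, all $p_0\in[0.7p,p]$ and all $0\le q\le m^{-\beta-\kappa_J-\delta}$, there are probability measures $\Pi_0,\Pi_1$ on $\{0\}\cup\{\mu\in J:|\mu|\ge u_m\}$ such that*
$$\Pi_0(\mu\ne0)=p_0,\qquad\Pi_1(\mu\ne0)=p_0+q,\qquad\chi^2(\Pi_1*\phi\,\|\,\Pi_0*\phi)\le m^{-1-\delta}.$$

**Theorem 5.** *Let $0<r<\beta<1$.*

1. *If $\kappa\ge0$, then for every $\delta>0$ and every estimator $\tilde\pi_m$,*
$$\liminf_{m\to\infty}\ \sup_{\boldsymbol\mu\in\mathcal Q_m(\beta,r)}\Pr\left\{|\tilde\pi_m/\pi_{1,m}-1|\ge m^{-\kappa-\delta}\right\}\ge\frac12.$$
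2. *If $r<r^*(\beta)$, then no estimator is uniformly consistent on $\mathcal Q_m^+(\beta,r)$.*

The classes $\mathcal Q_m(\beta,r)$ shrink as $r$ increases, and $r^*(\beta)<\beta$. So Theorems 2 to 5 combine into our main result.

**Corollary 1.** *Let $0<\beta<1$ and $r>0$, and take $\alpha=1/m$.*

1. *If $r>r^*(\beta)$, then $\hat\pi_m$ is uniformly consistent on $\mathcal Q_m(\beta,r)$.*
2. *If $r<r^*(\beta)$, then no estimator is uniformly consistent on $\mathcal Q_m(\beta,r)$, or even on $\mathcal Q_m^+(\beta,r)$.*
3. *If $r^*(\beta)<r<\beta$, then the minimax relative error on $\mathcal Q_m(\beta,r)$ is $m^{-\kappa(\beta,r)+o(1)}$ in probability, and $\hat\pi_m$ attains it.*

Negative values of $\kappa$ also have a statistical meaning.

**Theorem 6.** *Let $0<r<\beta<1$ and $0<s<1$. Consider testing*
$$H_0:\ m_1\le m^{1-\beta}\qquad\text{against}\qquad H_1:\ N(u_m)\ge m^{1-\beta}+m^s.$$
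*The minimax sum of the two error probabilities tends to $0$ if $s>1-\beta-\kappa$, and to $1$ if $s<1-\beta-\kappa$.*

Thus, below $r^*$, the number of signals can be multiplied by $m^{|\kappa|-\delta}$ without any test noticing. Even its order of magnitude cannot be estimated.

## 6. Discussion

Unequal signals are harder to count than equal ones because $\psi_K$ must be nearly constant over the whole range of possible strengths, and not merely large at one point. Counting exceedances of a threshold achieves this only for $r>2\beta-1$. The best solutions of (1) achieve it down to $r^*$, and no other procedure does better. In particular, the barrier at $m^{-1/2}$ noted in [9] belongs to the Fourier-type kernels and not to the integral equation method.

Several questions are not settled here. We make no claim about consistency on the curve $r=r^*(\beta)$ itself. We do not resolve the factors $m^{o(1)}$, and we prove optimality of the exponent only for $r<\beta$. We have not studied how to compute the kernels $K_{k,u}$ efficiently, or how the estimator behaves at moderate $m$. Finally, we assume independent Normal statistics with known variance. It would be interesting to find the corresponding obstacle problems for the exponential families in [9].

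## Appendix A. Tools from function theory

We use four known facts.

**(F1) Extended maximum principle** [21, §3.6]. Let $v$ be subharmonic and bounded above on a plane domain whose boundary contains an arc. If $\limsup v\le0$ at all but finitely many boundary points in the Riemann sphere, then $v\le0$.

**(F2) Upper limits and Hartogs' lemma** [21, §3.4; 14, §1.6]. Let $v_n$ be subharmonic on $\mathbb C$ and locally uniformly bounded above. The upper semicontinuous regularization $v$ of $\limsup v_n$ is subharmonic or identically $-\infty$. For every compact set $A$, $\limsup_n\max_Av_n\le\max_Av$.

**(F3) The Ohsawa–Takegoshi theorem in the plane** [19]. There is an absolute constant $C_0$ with the following property. If $V$ is subharmonic on $\mathbb C$ and $V(\zeta_0)>-\infty$, then some entire function $P$ satisfies
$$|P(\zeta_0)|^2=e^{V(\zeta_0)},\qquad\int_{\mathbb C}|P|^2e^{-V}\left(1+|\zeta-\zeta_0|^2\right)^{-2}dx\,dy\le C_0.$$

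**(F4) The slit disc estimate.** Let $v$ be subharmonic near the closed unit disc about $s$. Suppose $v\le A$ on the disc, where $A\ge0$, and $v\le0$ on one radius. Then $v(\zeta)\le(4A/\pi)|\zeta-s|^{1/2}$ on the disc. Indeed, a square root maps the slit disc onto a half disc, where the harmonic measure of the semicircle at $w$ is at most $(4/\pi)\arctan|w|$.

### A.1. Proof of Lemma 1

Monotonicity and $\kappa\le\kappa_+\le d$ follow from the definition. The constant $\min(0,-c)$ belongs to $\mathcal S_{\mathbb R}$, which gives the lower bound.

Put $b=\sqrt\beta$, so that $c+d=b^2/2$. On the strip $b/2<x<b$, the function $h-\{y^2-(x-b)^2+d\}$ is subharmonic and at most $b^2/4$. It is non-positive on $x=b/2$ by the first constraint, and on $x=b$ by the second. So (F1) gives (3).

For $0\le x\le b/2$ we have $h(x)\le b^2/4-c=d-b^2/4$. Together with (3), this gives $\kappa<d$ when $a<b$. ∎

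## Appendix B. Proofs related to the construction

### B.1. Proof of Theorem 1

Fix $(k,u)$ and put $X_i=\lambda K(z_i)$, so that $|X_i|\le1/2$. For $|t|\le1/2$,
$$e^{t-t^2}\le1+t,\qquad e^{-t+t^2}\le1-t+3t^2.$$
The first inequality is used in a similar way in [8]. It gives
$$\mathbb E\exp\sum_i(X_i-X_i^2)\le\prod_i\{1+\lambda\psi_K(\mu_i)\}\le e^{\lambda m_1}.$$
By Markov's inequality, $\Pr(T_{k,u}>m_1)\le\alpha/|\mathcal G_m|$. A union bound proves the first claim.

If $m_1\le k$, then $\sum_i\mathbb EX_i^2\le\lambda^2v(K;k)^2\le1/4$. By the second inequality and Markov's inequality, with probability at least $1-\alpha$,
$$\sum_i(X_i-X_i^2)\ge\lambda\sum_i\psi_K(\mu_i)-\tfrac34-\ln(1/\alpha).$$
Since $\psi_K\ge0$, we also have
$$\sum_i\psi_K(\mu_i)\ge N(u)-k\sup_{|\mu|\ge u}\{1-\psi_K(\mu)\}.$$
Dividing the first bound by $\lambda$ and using the choice of $K$ proves the second claim. ∎

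### B.2. Proof of Proposition 1

Fix a small $\varepsilon>0$. In this proof, $A\lesssim B$ means that $A\le m^{C\varepsilon}B$ for all large $m$, with $C$ absolute.

**Step 1: an entire function.** Choose $h\in\mathcal S_{\mathbb R}(\beta,r)$ and $x_0\in[0,a]$ with $h(x_0)\ge\kappa-\varepsilon$. Apply (F3) to $V=(1-2\varepsilon)Lh$ at $x_0$. Let $h^\sharp(\zeta)$ be the maximum of $h$ on the disc of radius $1/L$ about $\zeta$. The mean value inequality on that disc gives
$$|P(\zeta)|^2\le CL^2(1+|\zeta|)^4\,m^{(1-2\varepsilon)h^\sharp(\zeta)}. \tag{B.1}$$
The first two constraints on $h$ give
$$Lh^\sharp(\zeta)\le L\min(|\zeta|^2-c,\ y^2+d)+2|\zeta|+1.$$
The third constraint and (F4), with $A=3/2$, give $h^\sharp(x)\le o(1)$ uniformly over real $x$ with $|x|\ge a_m:=a-(2L)^{-1/2}$.

Define
$$Q(\zeta)=P(\zeta)\overline{P(\bar\zeta)}\,e^{-\varepsilon L\zeta^2},\qquad R(\zeta)=\zeta\{Q(\zeta)+Q(-\zeta)\}.$$
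The function $R$ is entire, odd, and non-negative on $[0,\infty)$. We have $|e^{-\varepsilon L\zeta^2}|=m^{\varepsilon(y^2-x^2)}$, and $(1+|\zeta|)^5e^{2|\zeta|}\le Cm^{\varepsilon|\zeta|^2/2}$ for large $m$. So (B.1) yields
$$|R(\zeta)|\lesssim m^{(1-\varepsilon/2)|\zeta|^2-c},\qquad|R(\zeta)|\lesssim m^{(1-\varepsilon/2)y^2-\varepsilon x^2/2+d}, \tag{B.2}$$
and
$$R(x)\lesssim m^{-\varepsilon x^2/2}\qquad\text{for }x\ge a_m. \tag{B.3}$$

**Step 2: the function $\psi$.** Let $\psi(z)=\int_0^{z/\sqrt{2L}}R(\zeta)\,d\zeta$. It is even, vanishes at $0$, and is non-decreasing on $[0,\infty)$. By (B.3), $\psi(\infty)-\psi(u_m-1)\lesssim1$.

By upper semicontinuity, $h\le h(x_0)+\varepsilon$ on a fixed disc about $x_0$. So (B.1) gives $|P|\le m^\varepsilon|P(x_0)|$ on a smaller fixed disc. By Cauchy's estimate, $|P|\ge|P(x_0)|/2$ within distance $m^{-2\varepsilon}$ of $x_0$, for large $m$. Integrating $R$ over a subinterval of $[0,a]$ that has length $m^{-2\varepsilon}$ and contains $x_0$, we obtain $\psi(u_m)\gtrsim m^\kappa$.

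Integrate the first bound in (B.2) along a ray. Integrate the second along the real axis and then vertically. This gives
$$|\psi(z)|\lesssim m^{-c}e^{(1-\varepsilon/4)|z|^2/2},\qquad|\psi(z)|\lesssim m^{d}e^{(1-\varepsilon/4)(\Im z)^2/2}. \tag{B.4}$$

**Step 3: solving the integral equation.** We use the classical inversion formula for the Weierstrass transform [13], and set
$$K(x)=\int\psi(x+\iota y)\phi(y)\,dy.$$
By (B.4), $K$ is well defined and $\|K\|_\infty\lesssim m^d$. It is real because $\psi$ is real on $\mathbb R$. The density $\phi(x)\phi(y)$ is rotation invariant, so the mean value property gives $\psi_K=\psi$.

Write $\psi(z)=\sum_nb_nz^n$. By (B.4) and Cauchy's estimates, $\sum_n|b_n||z|^n=O(e^{(1-\varepsilon/8)|z|^2/2})$ for fixed $m$. We may therefore integrate termwise. This gives $K=\sum_nb_n\mathrm{He}_n$ pointwise, where the Hermite polynomials $\mathrm{He}_n$ are orthogonal under $\phi$ with $\mathbb E_0\mathrm{He}_n^2=n!$. Fatou's lemma and Bargmann's identity [2] now give
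$$\mathbb E_0K^2\le\sum_nn!\,b_n^2=\frac1\pi\int_{\mathbb C}|\psi(z)|^2e^{-|z|^2}\,dA(z)\lesssim m^{-2c},$$
where $dA$ is area measure. Taking $\varepsilon$ small in terms of $\delta$ finishes the proof. ∎

### B.3. Proof of Theorem 2

The upper bound on $\hat m_1$ is part of Theorem 1. The lower bound is trivial if $\kappa\le0$, so let $\kappa>0$.

Let $k$ be the least power of $2$ that is at least $m^{1-\beta}$, and let $u=\lfloor u_m\rfloor$. Take $K$ from Proposition 1, with $\delta/4$ in place of $\delta$. Then $K/\psi_K(\infty)\in\mathcal K$ and $\psi_K(\infty)\ge m^{\kappa-\delta/4}$. Hence
$$\Delta_m(k,u)\le4m^{1-\beta-\kappa+\delta/2}.$$
The exponent is positive by Lemma 1. Since $N(u)\ge N(u_m)$ and $\ln(|\mathcal G_m|/\alpha^2)=O(L)$, Theorem 1 gives the claim. ∎

## Appendix C. Proofs related to the boundary

### C.1. Proof of Theorem 3

Fix $\Theta>0$, and write $\sigma=\sigma_\Theta$ and $y_0=\sigma(\Theta)$. We construct from $\sigma$ the extremal function of the obstacle problem, up to a scaling.

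**Step 1: properties of $\sigma$.** The walk has mean zero, finite variance and a positive step density, so $\tau<\infty$ almost surely. The function $\sigma$ is odd, and $|\sigma(\theta)-\theta|\le\Theta$ on $\mathbb R$. Put
$$\eta=\sigma1_{\{|s|>\Theta\}},\qquad\mathcal Tf=\omega*(f1_{\{|s|>\Theta\}}).$$
Conditioning on the first step gives $\sigma=\mathcal T\sigma=\omega*\eta$. So $\sigma$ extends holomorphically to $|\Im\theta|<\pi$, and $\sigma(\theta)-\theta$ is bounded on each closed substrip.

By optional stopping, $\mathcal T^n\mathrm{id}(\theta)=\mathbb E(W_n;\tau>n)\to\sigma(\theta)$. Since $\omega(\theta-s)\ge\omega(\theta+s)$ for $\theta,s\ge0$, the operator $\mathcal T$ preserves the order of odd functions on $[0,\infty)$.

Let $\ell$ be the odd function equal to $(\theta-\Theta)_+$ on $[0,\infty)$, and let $g(t)=\mathbb E(Y_1-t)_+$. For $\theta\ge0$,
$$\mathcal T\ell(\theta)=\ell(\theta)+g(|\theta-\Theta|)-g(\theta+\Theta)\ge\ell(\theta).$$
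Since $\mathrm{id}\ge\ell$, it follows that $\sigma\ge\mathcal T\ell$ on $[0,\infty)$. In particular,
$$0<\int_0^{2\Theta}\Pr(Y_1>t)\,dt\le y_0\le2\Theta. \tag{C.1}$$

Differentiating $\sigma=\omega*\eta$ gives
$$\sigma'=\mathcal T\sigma'+y_0\{\omega(\cdot-\Theta)+\omega(\cdot+\Theta)\}.$$
The derivative $\sigma'$ is bounded, and $\Pr(\tau>n)\to0$. Iterating this identity therefore shows that $\sigma'>0$ on $\mathbb R$.

**Step 2: two holomorphic functions.** Define
$$S(\theta)=-\iota\sigma(\theta)\quad(|\Im\theta|<\pi),\qquad Z(\theta)=\iota\sigma(\theta-\iota\pi)\quad(0<\Im\theta\le\pi).$$
Because $\eta$ is odd,
$$\sigma(\theta)=\sinh\tfrac\theta2\,M(-\cosh\theta),\quad Z(\theta)=\cosh\tfrac\theta2\,M(\cosh\theta),\quad M(v)=\frac2\pi\int_\Theta^\infty\frac{\sinh(s/2)\,\sigma(s)}{\cosh s-v}\,ds. \tag{C.2}$$
Put $w=\cosh(\theta/2)$. An integration by parts gives the second of the following two representations:
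$$Z(\theta)=\frac1{2\pi}\int_{\mathbb R}\frac{\eta(s)\,ds}{\sinh\{(s-\theta)/2\}}=\frac1\pi\int_{[\Theta,\infty)}\ln\frac{\cosh(s/2)+w}{\cosh(s/2)-w}\,d\eta(s). \tag{C.3}$$
Here $d\eta=y_0\delta_\Theta+\sigma'(s)\,ds$ is a positive measure.

The first integral in (C.3) is of Cauchy type. So $Z$ extends analytically across $\mathbb R\setminus\{\pm\Theta\}$, and $\Im Z=\eta$ there. Replacing $\eta(s)$ by $s$ in that integral gives $\iota\theta+\pi$. The difference $\eta(s)-s$ is bounded, and is Lipschitz away from $\pm\Theta$. Hence $Z(\theta)-\iota\theta$ is bounded outside any neighbourhood of $\pm\Theta$.

The second integral in (C.3) shows that $\Re Z>0$ for $0<\Im\theta<\pi$, and that $\Im Z$ is bounded near $\Theta$.

Let $\Sigma=\{\Re\theta>0,\ 0<\Im\theta<\pi/2\}$. On its boundary we have the following relations.

| Part of $\partial\Sigma$ | Relation |
|---|---|
| $\Im\theta=\pi/2$ | $S=\bar Z$ |
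| $[0,\iota\pi/2]$ | $S$ and $Z$ are real |
| $(0,\Theta)$ | $S=-\iota\sigma$, and $Z$ is real |
| $(\Theta,\infty)$ | $S=-\iota\,\Im Z$ |

Consider the full strip $0<\Im\theta<\pi/2$. There $\Re S$ is bounded. It vanishes on the lower edge and equals $\Re Z>0$ on the upper edge. Applying (F1) to $-\Re S$ and to $\Re(S-Z)$ gives
$$0\le\Re S\le\Re Z\quad\text{on }\Sigma. \tag{C.4}$$

**Step 3: the function $G=S+Z$.** The imaginary part of $G$ is bounded on $\Sigma$. It equals $-\sigma$ on $(0,\Theta)$, and vanishes on the rest of $\partial\Sigma\setminus\{\Theta\}$. The map $\sinh^2\theta$ takes $\Sigma$ onto the upper half-plane, so the Poisson formula gives
$$G(\theta)=\pi-\frac1\pi\int_0^\Theta\frac{\sigma(s)\sinh2s}{\sinh^2s-\sinh^2\theta}\,ds, \tag{C.5}$$
provided that the additive constant is $\pi$.

To check the constant, note that it is the limit of $G$ as $\Re\theta\to\infty$. On the upper edge, $G=2\,\Im\sigma$. The bounded holomorphic function $\sigma(\theta)-\theta$ is real on $\mathbb R$, so Cauchy's theorem gives
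$$\int_0^T\{G(t+\iota\pi/2)-\pi\}\,dt=O(1).$$
The constant is therefore $\pi$.

Formula (C.5) has the following consequences.

- We have $G>\pi$ on $(\Theta,\infty)$, and $G<\pi$ on the upper edge.
- The function $t\mapsto G(\iota t)$ is strictly increasing on $[0,\pi/2]$.
- Near $\Theta$, $G(\theta)+\pi^{-1}\sigma(\theta)\ln(\Theta-\theta)$ is holomorphic. So $\Re Z\to+\infty$ and $Z'(\theta)=O(|\theta-\Theta|^{-1})$ as $\theta\to\Theta$.

Evaluating (C.2) and (C.5) at $\theta=0$ gives
$$a_0:=Z(0)=\frac1\pi\int_\Theta^\infty\frac{\sigma(s)\,ds}{\sinh(s/2)}=\pi-\frac2\pi\int_0^\Theta\sigma(s)\coth s\,ds. \tag{C.6}$$

**Step 4: the free boundary.** The variable $w$ maps the half-strip $\Sigma'=\{\Re\theta>0,\ 0<\Im\theta<\pi\}$ onto the open first quadrant. There, by (C.3),
$$\frac{dZ}{dw}=\frac1\pi\int\frac{2\cosh(s/2)}{\cosh^2(s/2)-w^2}\,d\eta(s)$$
has positive imaginary part. The quadrant is convex, so $Z$ is injective on $\Sigma'$.

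The map $Z$ extends continuously to the boundary, with values in the Riemann sphere. By (C.3), it takes the imaginary $w$-axis onto the imaginary half-axis. It takes $0\le w<\cosh(\Theta/2)$ increasingly onto the real half-axis. It takes $\theta\in(\Theta,\infty)$ onto the curve
$$\Gamma_2=\{G(\theta)+\iota\sigma(\theta):\theta>\Theta\}.$$
This curve is a graph over $y\in(y_0,\infty)$ that lies in $x>\pi$. Along it, $x\to\infty$ as $y\downarrow y_0$, and $x\to\pi$ as $y\to\infty$.

Therefore $Z(\Sigma')$ is the part of the first quadrant that lies between the axes and $\Gamma_2$. Call the other part $\Omega_2$.

The curve $\Gamma_1=\{Z(t+\iota\pi/2):t\ge0\}$ starts at a point $x_1\in(0,a_0)$. It divides $Z(\Sigma')$ into $\Omega=Z(\Sigma)$ and a region $\Omega_1$ adjacent to the imaginary axis. On $\Gamma_1$ we have $x=G/2<\pi/2$. Since $\Re Z$ is bounded on the preimage of $\Omega_1$, (F1) shows that $x\le\pi/2$ on $\Omega_1$.

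**Step 5: the extremal function.** Regard $S$ and $G$ as functions of $\zeta=Z(\theta)$. On $\bar\Omega$, define
$$H(\zeta)=\Re\int_{a_0}^\zeta2S\,d\zeta,\qquad\text{so that}\qquad H_x-\iota H_y=2S.$$
By the boundary relations, $\nabla H=\nabla|\zeta|^2$ on $\Gamma_1$, and $\nabla H=\nabla y^2$ on $\Gamma_2$. So there are constants $c_0$ and $d_0$ for which the definitions
$$H=|\zeta|^2-c_0\ \text{ on }\Omega_1,\qquad H=y^2+d_0\ \text{ on }\Omega_2$$
give a $C^1$ function on the quadrant. Extend $H$ evenly in $x$ and in $y$.

On the real axis, $H=0$ on $[a_0,\infty)$. On $[0,a_0]$, $H$ is strictly increasing, because $S(\iota t)>0$ for $0<t\le\pi/2$ by (C.2). In particular, $c_0=-H(0)>0$.

The function $H$ is locally Lipschitz, and its Laplacian is $4$, $0$ and $2$ on the three regions. The derivative $H_y(x,0+)$ equals $0$ on $[0,a_0)$ and $2\sigma>0$ on $(a_0,\infty)$. Hence $H$ is subharmonic on $\mathbb C$.

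Next we identify the constants. On $\Omega$,
$$H-2y_0y=\Re\int_0^\theta2(S+\iota y_0)Z'\,d\theta.$$
The integrand is bounded near $\Theta$, so this expression has a limit as $\theta\to\Theta$. Approaching along $(0,\Theta)$ shows that the limit is $0$. Approaching along $(\Theta,\infty)$ then gives
$$d_0=y_0^2.$$

By (C.4), $H_x=2\min(x,\Re G-x)$ on $\Omega$, while $H_x=2\min(x,\pi-x)$ on $\Omega_1$. As $y\to\infty$, $G\to\pi$ uniformly on $\Omega$. Integrate $H_x$ horizontally from the imaginary axis to $\Gamma_2$, and let $y\to\infty$. This gives
$$c_0+d_0=\int_0^\pi2\min(x,\pi-x)\,dx=\frac{\pi^2}2. \tag{C.7}$$

Finally we check the constraints. By (C.4), $0\le H_x\le2x$ throughout the quadrant. Integrating from $x=0$ gives
$$y^2-c_0\le H\le|\zeta|^2-c_0. \tag{C.8}$$
Fix $y$ and let $x\to\infty$. The point $\zeta$ either lies in $\bar\Omega_2$, or lies in $\Omega$ with $\theta\to\Theta$. In the second case, $H=2y_0y+o(1)\le y^2+d_0+o(1)$. Since $H_x\ge0$, we conclude that $H\le y^2+d_0$ everywhere.

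**Step 6: the sign of $\kappa$.** Define $\beta$ and $r^*$ by (4), and put $t_0=\sqrt\beta/\pi$. By (C.6) and (C.7),
$$t_0^2d_0=d,\qquad t_0^2c_0=c,\qquad t_0a_0=\sqrt{r^*}=:a^*.$$
Since $c_0>0$ and $y_0>0$, we have $1/2<\beta<1$. The function $H^*(\zeta)=t_0^2H(\zeta/t_0)$ belongs to $\mathcal S_{\mathbb R}(\beta,r)$ for every $r>0$.

Suppose $r>r^*$, and fix $x_0\in(a^*,a)$. Then $H^*(x_0)=0$, and $H^*>0$ at nearby non-real points. Both obstacles $|\zeta|^2-c$ and $y^2+d$ are positive at $x_0$, because $0=H^*(a^*)\le a^{*2}-c$. Replace $H^*$ inside a small disc about $x_0$ by the Poisson integral of its boundary values. The result is subharmonic, belongs to $\mathcal S_{\mathbb R}(\beta,r)$, and is positive at $x_0$. So $\kappa>0$.

Suppose $r<r^*$, and let $h\in\mathcal S_{[0,\infty)}(\beta,r)$. Let $D$ be the union of $t_0\Omega$, its reflection in the real axis, and the interval $(t_0x_1,a^*)$. Then $H^*$ is harmonic on $D$.

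At each finite boundary point of $D$, the function $H^*$ equals one of the three upper bounds imposed on $h$. By (C.8), $h-H^*\le c+d$ on $D$. So (F1) gives $h\le H^*$ on $D$. On $[0,t_0x_1]$ we have $h\le x^2-c=H^*$ directly. Therefore
$$\kappa=\kappa_+=H^*(a)<0.$$

**Step 7: the range of $\beta$.** Almost surely the walk does not land on $\pm\Theta$. So $\sigma_\Theta(\Theta)$ is continuous in $\Theta$, by bounded convergence.

By (C.1), $\beta\to1$ as $\Theta\to0$. As $\Theta\to\infty$, the first formula in (C.6) and the bound $\sigma(s)\le2s$ for $s\ge\Theta$ give $a_0\to0$. Since $0<c\le r^*$, it follows that $\beta\to1/2$. So $\beta$ takes every value in $(1/2,1)$.

By Step 6, $r^*$ is the point where $\kappa(\beta,\cdot)$ changes sign, so it is determined by $\beta$.

Finally, let $\beta\le1/2$ and $r>0$. Taking $\Theta$ large gives a $\beta'>1/2$ with $r^*(\beta')<r$. By Lemma 1, $\kappa(\beta,r)\ge\kappa(\beta',r)>0$. ∎

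### C.2. Proof of Theorem 4

We keep the notation of C.1.

**An area formula.** For $0\le t\le\pi$, consider the point
$$\big(Z(\iota t),S(\iota t)\big)=\big(\cos\tfrac t2\,M(\cos t),\ \sin\tfrac t2\,M(-\cos t)\big).$$
It traces a decreasing graph from $(a_0,0)$ to $(0,a_0)$. The graph is symmetric about the diagonal, which it meets at $(x_1,x_1)$. The area under it is therefore
$$x_1^2+2\int_{x_1}^{a_0}S\,dx=x_1^2+H(a_0)-H(x_1)=c_0.$$

The function $M$ is strictly increasing on $[-1,1]$, with $M(1)=a_0$ and $M(-1)\ge a_0\tanh^2(\Theta/2)$. So the graph lies between the circles of radii $M(-1)$ and $a_0$, and strictly inside the larger one except at its endpoints. Hence
$$\frac\pi4a_0^2\tanh^4\frac\Theta2\le c_0<\frac\pi4a_0^2. \tag{C.9}$$
Also $Z+S=G(\iota t)>a_0$ for $0<t\le\pi/2$. By symmetry the graph lies above its chord, so $c_0>a_0^2/2$. After scaling, these bounds give
$$\frac4\pi\Big(\beta-\frac12\Big)<r^*<2\beta-1.$$

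**The limit $\beta\downarrow1/2$.** By Step 7, $\Theta\to\infty$ in this limit. By (C.6), $a_0\ge(4y_0/\pi)e^{-\Theta/2}$, and $y_0$ is bounded below by (C.1). So $e^{-\Theta}=O(a_0^2)=O(c_0)$. Now (C.9) gives the first expansion.

**The limit $\beta\uparrow1$.** By (C.2), for $0<s\le\Theta$,
$$1\le\frac{\sigma(s)/\sinh(s/2)}{y_0/\sinh(\Theta/2)}\le\frac{2\cosh\Theta}{1+\cosh\Theta}.$$
We also have
$$\sinh(s/2)\coth s=\tfrac12\cosh(s/2)\{1+\tanh^2(s/2)\}.$$
It follows that $\int_0^\Theta\sigma(s)\coth s\,ds>y_0$ for every $\Theta$, and that this integral is $y_0\{1+O(\Theta^2)\}$ as $\Theta\to0$.

Since $t_0y_0=\sqrt d$, the first fact and (C.6) give $\sqrt{r^*}<\sqrt\beta-(2/\pi)\sqrt d$. As $\beta\uparrow1$, we have $y_0\to0$, so (C.1) gives $\Theta=O(y_0)=O(\sqrt d)$. The second fact then gives the second expansion.

**Comparison with $\rho$.** For $\beta\le3/4$, the inequality $r^*>\rho$ follows from $4/\pi>1$. For $\beta>3/4$, we have $\beta/4<r^*<\beta$. Applying (3) to $H^*$ at $a^*$ gives
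$$a^*\ge\sqrt\beta-\sqrt{(1-\beta)/2}.$$
The right side exceeds $1-\sqrt{1-\beta}$, because
$$(1-2^{-1/2})(1+\sqrt\beta)>\tfrac12>\sqrt{1-\beta}.$$
∎

## Appendix D. Proofs related to the non-existence results

Fix $0<r<\beta<1$ and $J$, and write $u=u_m$ and $p=m^{-\beta}$. Let
$$E=\{\mu\in J:u\le|\mu|\le u+L\}.$$
Let $\Lambda$ be the uniform distribution on the points of $E$ for which $|\mu|-u$ is an integer. Put $f_*=\phi+p\,\Lambda*\phi$, and let $\|\cdot\|_*$ be the norm of $L^2(f_*)$.

### D.1. Proof of Proposition 2

First we prove the following lemma, in which $\operatorname{osc}_E\psi=\max_E\psi-\min_E\psi$.

**Lemma 2.** *Let $\delta>0$. For all large $m$ and all $K\in L^2(f_*)$,*
$$|\psi_K(u)-\psi_K(0)|\le m^{\kappa_J+\delta}\left(\operatorname{osc}_E\psi_K+m^{\beta-1/2}\|K\|_*\right).$$

*Proof.* Suppose the inequality fails along a subsequence, for kernels $K=K_m$. Normalize them so that the bracket equals $1$. Then $\mathbb E_0K^2\le m^{1-2\beta}$, and $\mathbb E_sK^2\le CLm^{1-\beta}$ for $s$ in the support of $\Lambda$.

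For $0\le s\le u$ we have $\phi_s\le m^r\phi+\phi_u$. This is checked separately on $x<-u$, on $|x|\le u$ and on $x>u$. Since $r<\beta$, the bound $\mathbb E_sK^2\le CLm^{1-\beta}$ also holds for all $s\in J$ with $|s|\le u$.

Let $F_m(\zeta)=\psi_K(\sqrt{2L}\,\zeta)$. Apply (2) once with $s=0$, and once with the nearest $s$ covered by the bounds above. Locally uniformly in $\zeta$, this gives
$$L^{-1}\ln|F_m(\zeta)|\le\min\left\{|\zeta|^2-c,\ y^2+\operatorname{dist}(x,J)^2+d\right\}+o(1).$$
By Cauchy's estimate on discs of radius $1/L$, the subharmonic function $g_m=L^{-1}\ln|F_m'|$ satisfies the same bound.

Fix $s\in J$ with $|s|\ge a$. For large $m$, we have $|F_m-F_m(a)|\le1$ on the unit segment from $s$ that points away from the origin. On the unit disc about $s$, we have $|F_m-F_m(a)|\le m^A$ for some $A=A(s)>0$. By (F4) and Cauchy's estimate,
$$g_m(\zeta)\le2A|\zeta-s|^{1/2}+o(1)\qquad\text{for }|\zeta-s|\le1/2.$$

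So the regularized upper limit of $g_m$ belongs to $\mathcal S_J(\beta,r)$ or is identically $-\infty$. By (F2), $\max_{[0,a]}g_m\le\kappa_J+o(1)$. Hence
$$|F_m(a)-F_m(0)|\le m^{\kappa_J+o(1)},$$
which is a contradiction. ∎

Now we prove the proposition. Let $\mathcal V$ be the set of finite signed measures $\nu$ on $E$ with $\nu(E)=0$ and $\nu_+(E)\le p/10$. In $L^2(f_*)$, consider
$$e=\frac{q(\phi_u-\phi)}{f_*},\qquad\mathcal C=\left\{\frac{\nu*\phi}{f_*}:\nu\in\mathcal V\right\}.$$
The set $\mathcal C$ is convex and symmetric. By the dual formula for the distance to a convex set,
$$\operatorname{dist}(e,\mathcal C)=\sup_{\|K\|_*\le1}\left[q\{\psi_K(u)-\psi_K(0)\}-\frac p{10}\operatorname{osc}_E\psi_K\right].$$
Apply Lemma 2 with $\delta/4$ in place of $\delta$. For large $m$, the distance is at most $m^{-1/2-3\delta/4}$. So some $\nu\in\mathcal V$ satisfies
$$\int\frac{\{q(\phi_u-\phi)+\nu*\phi\}^2}{f_*}\le4m^{-1-3\delta/2}.$$

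Define
$$\Pi_0=(1-p_0)\delta_0+0.6p\,\Lambda+\nu_-+\{p_0-0.6p-\nu_-(E)\}\delta_u,\qquad\Pi_1=\Pi_0+\nu+q(\delta_u-\delta_0).$$
By Lemma 1, $q\to0$. So both are probability measures for large $m$, and they have the required masses. Finally, $\Pi_0*\phi\ge f_*/2$, so the $\chi^2$-divergence is at most $8m^{-1-3\delta/2}\le m^{-1-\delta}$. ∎

### D.2. Proof of Theorem 5

Draw the $\mu_i$ independently from $\Pi_j$, for $j=0$ or $1$. The $\chi^2$-divergence between the two laws of the data is at most $(1+m^{-1-\delta})^m-1\to0$. So the sum of the errors of any test between them tends to $1$.

Under either prior, $m_1$ is binomial. If $mq/\sqrt{mp}\to\infty$, Chebyshev's inequality gives
$$\pi_{1,m}=p_0+jq+o_P(q)\quad\text{under }\Pi_j. \tag{D.1}$$

For the first claim, we may decrease $\delta$ so that $\kappa+\delta<d$, by Lemma 1. Take $J=\mathbb R$, $p_0=0.7p$ and $q=m^{-\beta-\kappa-\delta/2}$. Then (D.1) holds, and both priors give $\mathcal Q_m(\beta,r)$ probability tending to one. On this class, a relative error below $m^{-\kappa-\delta}$ is an absolute error $o(q)$. Consider the test that rejects when $\tilde\pi_m>p_0+q/2$. Its sum of errors is at most twice the supremum in the statement, plus $o(1)$. This proves the claim.

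For the second claim, Theorem 3 gives $\kappa_+<0$. So we may take $J=[0,\infty)$, $p_0=0.7p$ and $q=0.2p$. Both priors then concentrate on $\mathcal Q_m^+(\beta,r)$. By (D.1), a uniformly consistent estimator would distinguish them, which is impossible. ∎

### D.3. Proof of Theorem 6

**Lower bound.** Let $s<1-\beta-\kappa$. Since $\kappa<d$, we can choose $s'$ with
$$\max(s,d)<s'<1-\beta-\kappa.$$
Apply Proposition 2 with $J=\mathbb R$, $q=m^{s'-1}$ and $p_0=p-\min(q/2,\,0.3p)$. Chebyshev's inequality shows that $\Pi_0^{\otimes m}$ concentrates on $H_0$, and that $\Pi_1^{\otimes m}$ concentrates on $H_1$. As in D.2, the sum of the errors of any test tends to $1$.

**Upper bound.** Let $s>1-\beta-\kappa$, and choose $\delta>0$ with $s+\kappa>1-\beta+3\delta$. Take $K$ and $\psi$ from Proposition 1, and put $k=m^{1-\beta}$. Reject $H_0$ if
$$\sum_iK(z_i)>k\psi(\infty)+km^\delta\qquad\text{or}\qquad\sum_iK^2(z_i)>k^2m^{2\delta}.$$
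Let $V=\sum_i\mathbb EK^2(z_i)$.

Under $H_0$, we have $\sum_i\psi(\mu_i)\le k\psi(\infty)$ and $V\le2k^2m^\delta$. By the inequalities of Chebyshev and Markov, the rejection probability is $O(m^{-\delta})$.

Under $H_1$, suppose first that $V\ge2k^2m^{2\delta}$. The variance of $\sum_iK^2(z_i)$ is at most $\|K\|_\infty^2V\le km^\delta V$. So the second condition holds with probability tending to one, uniformly.

Suppose instead that $V<2k^2m^{2\delta}$. Then $\sum_iK(z_i)$ has standard deviation $O(km^\delta)$. Its mean is at least
$$(k+m^s)\psi(u_m)\ge k\psi(\infty)-km^\delta+m^{s+\kappa-\delta}\ge k\psi(\infty)-km^\delta+km^{2\delta}.$$
So the first condition holds with probability tending to one, uniformly. ∎
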